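\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Real}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Heis}{Heis}

\begin{document}
\title{Integrality of theta lifts from orthogonal to symplectic groups in all cohomological degrees}
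\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a rational quadratic space of even dimension and any signature. We extend the Kudla--Millson lift, and Berger's version of it for similitude groups, to maps from the Betti cohomology of the orthogonal group to the coherent cohomology, in every degree, of toroidally compactified Siegel modular varieties. We prove that these maps are $p$-integral for every prime $p$ of good reduction, including $p=2$, and that they are defined on torsion classes. We further prove an Eichler commutation relation for derived Hecke operators, and a non-vanishing theorem for the lift to $H^1$ in signature $(2n-1,1)$.
\end{abstract}

\section{Introduction}
Theta lifts are defined by integrals, and it is a basic problem to decide whether they respect the arithmetic structures on either side. Rationality theorems go back to Shimura and to Harris and Kudla \cite{HK}, and integrality theorems to Prasanna \cite{Pr}, among others. Let $V$ be a rational quadratic space of even dimension $m$ and signature $(s,t)$, and $Y$ an associated locally symmetric space. Kudla and Millson \cite{KM} lift classes in $H^{(s-n)t}_c(Y,\C)$ to holomorphic Siegel modular forms of genus $n$ and weight $m/2$. Berger \cite{Be} extended this to similitude groups. For $s>t$, $t$ odd and a particular Schwartz function, he deduced from the Fourier expansion that the lift is $p$-integral for almost all $p$. His theorem concerns a single cohomological degree. In signature $(3,1)$ and genus $2$, for instance, it applies to the class of a Bianchi cusp form in $H^1$, but not to its class in $H^2$.

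We show that integrality holds in every degree. Let $(s,t)$ and $n$ be arbitrary, and let $p$ be any prime at which $V$ has an even self-dual lattice. Let $\ol X$ be a toroidal compactification of the Siegel moduli scheme of level prime to $p$, and $\cL_m$ the line bundle of weight $m/2$. For every integral Schwartz function away from $p$ and every $i\ge0$ we construct a map
$$\theta^i:H_c^{(s-n)t+i}(Y,\Lambda)\longrightarrow H^i(\ol X_\Lambda,\cL_m),$$
where $\Lambda$ is a ring of $p$-integral algebraic numbers or any quotient of it. Over $\C$ it is an explicit theta integral, with no period or undetermined constant, and for $i=0$ this integral is the one in \cite{KM} and \cite{Be} (Theorem \ref{main} and Corollary \ref{simil}).

In Section \ref{lift} we define the integrals by completing the Kudla--Millson form to a cocycle. For $i>0$ integrality cannot be read off from a $q$-expansion, so in Section \ref{kernel} we construct the theta kernel algebraically, from a non-ample line bundle on a power of the universal abelian scheme. The main difficulty is to extend the kernel across the boundary, which is needed for the target of $\theta^i$ to be finitely generated. We first bound the order of its poles, and then use Hecke correspondences to make the bound arbitrarily small.

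In Section \ref{Hecke} we prove that the maps $\theta^i$ intertwine Venkatesh's derived Hecke operators, which link the different degrees (Theorem \ref{Eichler}). In Section \ref{hyp} we show that $\theta^0$ and $\theta^1$ are both non-zero on a large class of cusp forms in signature $(2n-1,1)$ (Theorem \ref{nonzero}). For Bianchi forms it follows that the constants in Venkatesh's conjecture \cite{V} also describe the derived Hecke action on the coherent cohomology classes of the lift of Harris, Soudry and Taylor \cite{HST}.

The closest earlier work is that of Kallal and Venkatesh, who have announced an algebraic theory of the Kudla--Millson modular forms that allows torsion coefficients (see \cite{Ka}). The idea of using equivariant coherent cohomology of non-ample line bundles is theirs, and builds on work of Mumford, Moret-Bailly, Faltings--Chai and Candelori. We know their work only from announcements, which do not mention lifts to higher cohomology of $\ol X$, and we use none of its results. Horawa and Prasanna \cite{HP} consider maps $H^1\to H^0$ and $H^2\to H^1$ on the eigenspace of a Bianchi newform, normalised so as to be rational, and compare the archimedean motivic actions up to $\Q^\times$. Theta series were used to compute derived Hecke operators on dihedral forms of weight one in \cite{DHRV}.

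We treat only scalar weight. We make no claim about non-vanishing modulo $p$, or about primes $p$ dividing the level, some of which are allowed in \cite{Be} for $i=0$.

\section{Notation and terminology}

\subsection{Orthogonal groups}
Let $V$ be a nondegenerate quadratic space over $\Q$ of even dimension $m$ and signature $(s,t)$. For $x\in V^n$ put $Q(x)=\frac12((x_a,x_b))_{a,b}$. Fix a prime $p$ and an even self-dual $\Z_{(p)}$-lattice $L_{(p)}\subset V$. A \emph{lattice} in $V$ will mean an even $\Z$-lattice $L$ with $L\otimes\Z_{(p)}=L_{(p)}$. Write $\A^p$ for the finite adeles away from $p$.

Put $H={\rm SO}(V)$, and let $H_+$ be the stabiliser of $L_{(p)}$ in $H(\Q)\cap H(\Real)^0$. Let $D$ be the space of negative $t$-planes in $V(\Real)$. We orient $D$ and its tautological bundle. For a neat compact open $K\subset H(\A^p)$,
$$Y_K=H_+\backslash D\times H(\A^p)/K=\coprod_j\Gamma_j\backslash D$$
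is an oriented manifold of dimension $st$, homotopy equivalent to a finite complex.

Fix a prime $\wp\mid p$ of $\ol\Q\subset\C$. Let $R$ be the valuation ring at $\wp$ of a sufficiently large finite extension of the inertia field of $\wp$. It is a strictly henselian discrete valuation ring. We assume that it contains the square roots of all integers prime to $p$. For odd $p$ the inertia field itself will do. We write $\Lambda$ for $R$ or a quotient of $R$.

\subsection{Symplectic groups}
Let $G={\rm Sp}_n\subset{\rm GL}_{2n}$ act on $W=W^+\oplus W^-$, where $n\geq1$ and $W^\pm$ are the standard Lagrangians. Let $\mathbf H_n$ be the Siegel half space, $\mathbf e(x)=\exp(2\pi ix)$, and $\omega$ the Weil representation for the standard additive character. Let $\cS$ be the module of $R$-valued Schwartz functions on $V(\A^p)^n$. It is stable under $H(\A^p)\times G(\A^p)$. We extend each $\varphi\in\cS$ to $V(\A_f)^n$ by the characteristic function of $L_p^n$.

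For $N\ge3$ prime to $p$ let $X_N/R$ be the moduli scheme of principally polarised abelian schemes of dimension $n$ with symplectic level $N$ structure. It is smooth with geometrically irreducible fibres \cite{FC}. The group $G(\A^p)$ acts on $X=\varprojlim X_N$, and by quasi-isogenies on the universal abelian scheme $\mathcal A$. For neat open $K'\subset G(\hat\Z^p)$ let $\ol X_{K'}$ be a smooth projective toroidal compactification of $X/K'$. Let $\cL_m$ be the $(m/2)$-th power of the determinant of the Hodge bundle, canonically extended. Over $\mathbf H_n$ we trivialise the Hodge bundle by $2\pi i$ times the coordinate differentials of $\C^n$, as for $q$-expansions.

A \emph{log form} along a normal crossings divisor is a smooth form on the complement whose coefficients in a logarithmic frame, and all their derivatives by logarithmic vector fields, are bounded by powers of $|\log|q||$, where $q$ is an equation of the divisor. Log forms of type $(0,*)$ give a fine resolution of any vector bundle, compatible with pull-back (\cite[\S2]{BKK}; cf.\ \cite{Ha}).

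\subsection{Hecke operators}
Let $U$ be a compact open subgroup of a locally profinite group $\mathsf G$, and $o$ the base point of $\mathsf G/U$. A \emph{derived Hecke operator} \cite[\S2]{V} is an invariant function $T(y,y')\in H^*({\rm Stab}(y,y'),\Lambda)$ on $(\mathsf G/U)^2$, supported on finitely many orbits. It acts on the $U$-cohomology of a smooth $\mathsf G$-module by
\begin{equation}\label{action}
Tf=\sum_{y=g\cdot o}{\rm cores}_{U_y}^U\bigl(T(o,y)\cup gf\bigr),
\end{equation}
where $y$ runs over the $U$-orbits. The same formula defines an action on $H^*(Y_K,\Lambda)$ and $H_c^*(Y_K,\Lambda)$. Up to sign, the adjoint of $T$ under Poincar\'e duality is $T^\vee(y,y')=T(y',y)$. The operators of degree $0$ are the usual Hecke operators.

\section{Theta lift}\label{lift}

\subsection{Definition of the Schwartz form}
Choose an orthogonal basis of $V(\Real)$ with $(e_j,e_j)=\pm1$. The index $\alpha$ runs over the positive vectors, $\mu$ over the negative ones, $j$ over both, and $a,b$ over $1,\dots,n$. The operators
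$$z_{ja}=\frac{2\pi x_{ja}-\partial/\partial x_{ja}}{2\sqrt\pi},\qquad \partial_{ja}=\frac{2\pi x_{ja}+\partial/\partial x_{ja}}{2\sqrt\pi}$$
identify the polynomial Fock space in $S(V(\Real)^n)$ with $\C[z_{ja}]$. The Gaussian corresponds to $1$, and $\partial_{ja}$ to $\partial/\partial z_{ja}$.

The space $D\times\mathbf H_n\times V(\C)^n$ is homogeneous under the semidirect product of $H(\Real)^0\times G(\Real)$ with the real Heisenberg group. We write its points as $(Z,\tau,w)$, with $v={\rm Im}\,\tau$ and $w=\xi\tau+\xi'$ for real $\xi,\xi'$. We consider forms of any degree in $Z$ and of type $(0,*)$ in $(\tau,w)$, with differential $d=d_D+\bar\partial$. At the base point the three sets of directions act on the Fock space through
$$X_{\alpha\mu}=\sum_a(z_{\alpha a}z_{\mu a}-\partial_{\alpha a}\partial_{\mu a}),\qquad P_{ab}=\sum_\alpha\partial_{\alpha a}\partial_{\alpha b}-\sum_\mu z_{\mu a}z_{\mu b},$$
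and $l_{\alpha a}=\partial_{\alpha a}$, $l_{\mu a}=z_{\mu a}$. On invariant Fock-valued forms we therefore have
$$d=d_0+\sum\kappa_{\alpha\mu}X_{\alpha\mu}+\tfrac12\sum\sigma_{ab}P_{ab}+\sum u_{ja}l_{ja},$$
where $\kappa_{\alpha\mu}$, $\sigma_{ab}=\sigma_{ba}$, $u_{ja}$ are the dual $1$-forms and $d_0$ is the relative Lie algebra differential for trivial coefficients. From the commutators, $d_0\kappa=d_0\sigma=0$ and $d_0u_{\mu a}=\sum_\alpha\kappa_{\alpha\mu}u_{\alpha a}$. Since $\partial/\partial\bar w_{\mu a}$ acts by $\frac i2(\partial/\partial x_{\mu a}-2\pi x_{\mu a})$, we have $u_{\mu a}=-2\sqrt\pi\,(d\xi_{\mu a})^{0,1}$. Put
$$\zeta_{\mu a}=u_{\mu a}+\sum_\alpha z_{\alpha a}\kappa_{\alpha\mu}-\tfrac12\sum_bz_{\mu b}\sigma_{ab},\qquad\Psi=(2\pi)^{-nt/2}\prod_{\mu,a}\zeta_{\mu a}.$$

\begin{lem}\label{closed}
The form $\Psi$ defines a closed invariant form of degree $nt$ and weight $m/2$.
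\end{lem}

\begin{proof}
Under ${\rm SO}(s)\times{\rm SO}(t)\times U(n)$ the $\zeta_{\mu a}$ transform dually to the $z_{\mu a}$, so their product transforms by the character $\det^t$ of $U(n)$. The Gaussian has weight $(s-t)/2$. This gives the invariance and the weight.

Write $d=\sum z_{\mu a}\zeta_{\mu a}+d_1+d_2$ with
$$d_1=d_0+\sum u_{\alpha a}\partial_{\alpha a},\qquad d_2=\tfrac12\sum\sigma_{ab}\partial_{\alpha a}\partial_{\alpha b}-\sum\kappa_{\alpha\mu}\partial_{\alpha a}\partial_{\mu a}.$$
The first term kills $\Psi$ because $\zeta_{\mu a}^2=0$. The odd derivation $d_1$ kills every $\zeta_{\mu a}$. By the chain rule,
$$\partial_{\alpha b}\Psi=\sum_\mu\kappa_{\alpha\mu}\frac{\partial\Psi}{\partial u_{\mu b}},\qquad\partial_{\mu a}\Psi=-\tfrac12\sum_b\sigma_{ab}\frac{\partial\Psi}{\partial u_{\mu b}}.$$
Hence $\sum_\mu\kappa_{\alpha\mu}\partial_{\mu a}\Psi=\frac12\sum_b\sigma_{ab}\partial_{\alpha b}\Psi$. Applying $\partial_{\alpha a}$ and summing gives $d_2\Psi=0$.
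\end{proof}

Setting all $u_{ja}=0$ in $\Psi$ we obtain a form $\sum_i\Phi^i$ on $D\times\mathbf H_n$, where $\Phi^i$ has degree $nt-i$ on $D$ and type $(0,i)$ on $\mathbf H_n$. The term $\Phi^0$ is the Kudla--Millson form, normalised as in \cite{Be}. A form playing the role of $\Phi^1$ occurs in the proof of holomorphy in \cite{KM}.

\subsection{Isometry and similitude lifts}
For $\varphi\in\cS\otimes\C$ let $\theta(\Psi,\varphi)$ be the theta series of $\Psi\otimes\varphi$. By Lemma \ref{closed} it is a closed form on $D\times\mathbf H_n\times V(\C)^n$, and it transforms like a Jacobi form of weight $m/2$ and index $Q$. For fixed $(Z,\tau)$ it is, up to a sign depending on orientations,
\begin{equation}\label{fibre}
\sum_{x\in V^n}\varphi(x)\,\mathbf e\bigl(\tr\tau Q(x)+\tr(x,w)\bigr)\,U_Z(x+\xi)^{0,nt}.
\end{equation}
Here $\xi_Z$ is the projection of $\xi$ to $Z^n$, and $U_Z(\xi)$ is the multiple of $\exp(4\pi\tr Q(\xi_Z)v)\,d\xi_Z$ that has integral $1$ over $Z^n$. At the base point this follows from the formula for $u_{\mu a}$, and elsewhere by translation.

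The other components have the same exponential factors, multiplied by polynomials in $x$, $\xi$ and $v^{\pm1/2}$. The absolute value of the exponential factor is $\exp(2\pi\tr Q(\xi)v-\pi\|(x+\xi)v^{1/2}\|_Z^2)$, where $\|\cdot\|_Z$ is the majorant at $Z$. So for $Z$ in a compact set and $v^{-1}$ bounded, each derivative of each coefficient of $\theta(\Psi,\varphi)$ is
\begin{equation}\label{estimate}
O\bigl((1+|\tau|+|w|)^M\exp(2\pi\tr Q(\xi)v)\bigr)\quad\text{for some }M.
\end{equation}

Let $\varphi$ be $K\times K'$-invariant. Put $w=0$ in $\theta(\Psi,\omega(h)\varphi)$, for $h\in H(\A^p)$. We get a closed form $\sum_i\theta(\Phi^i,\varphi)$ on $Y_K\times(X/K')(\C)$, which by (\ref{estimate}) is a log form in the second variable.

\begin{defn}\label{analytic}
For $[\eta]\in H_c^{(s-n)t+i}(Y_K,\C)$ put
$$\theta^i_\varphi(\eta)=\Bigl[\int_{Y_K}\eta\wedge\theta(\Phi^i,\varphi)\Bigr]\in H^i(\ol X_{K',\C},\cL_m).$$
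\end{defn}

By Stokes' theorem the integral is $\bar\partial$-closed and its class depends only on $[\eta]$.

For similitude groups we follow \cite[\S3.2]{Be}. Let $\eta$ be a class on the locally symmetric space of ${\rm GO}(V)$, and let $g\in{\rm GSp}_n(\A_f)$ and $h\in{\rm GO}(V)(\A_f)$ have the same multiplier $\lambda$. Put $g_1=g\,{\rm diag}(1,\lambda^{-1})$. On the connected component through $g$, the \emph{similitude lift} of degree $i$ is the isometry lift of $\eta(\cdot\,h)$ for $\Phi^i$ and the Schwartz function
\begin{equation}\label{twist}
|\lambda|^{-mn/4}\,\omega(g_1)(\varphi\circ h^{-1}).
\end{equation}
It is zero on the components which contain no such $g$.

\section{The integral theta kernel}\label{kernel}

\subsection{Definition of the theta bundle}
For a lattice $L$ let $B_{L,N}=\mathcal A\otimes L$, an abelian scheme over $X_N$. Write $Q=\sum_{j\le k}q_{jk}x_jx_k$ in a basis of $L$, and put
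$$\cT_L=\bigotimes_{j\le k}({\rm pr}_j,{\rm pr}_k)^*\mathcal P^{q_{jk}},$$
where $\mathcal P$ is the Poincar\'e bundle on $\mathcal A\times\mathcal A$. As $\mathcal P$ is symmetric and bilinear, this rigidified line bundle is independent of the basis and compatible with passage to sublattices. We obtain a line bundle $\cT$ on $B=\varprojlim_{L,N}B_{L,N}$, equivariant under $H_+\times G(\A^p)$, with $[d]^*\cT=\cT^{d^2}$. Over $\C$ its factor of automorphy is that of Jacobi forms of index $Q$. Let $\pi:B\to X$ be the projection and $\iota$ the zero section.

Let $\Heis$ be the Heisenberg group of $V\otimes W(\A^p)$, with centre the roots of unity of order prime to $p$. It acts on $\cT$ through Mumford's symmetric lifts of the translations of $B$ \cite[\S4]{Tata}. Let $T_L\subset\Heis$ be the group of deck transformations of $B\to\varprojlim_NB_{L,N}$. Its pro-order is prime to $p$, and $\cS^{T_L}$ is the module of functions on $(L^\vee/L)^n$. By the Stone--von Neumann theorem \cite[Ch.~V]{MB}, every smooth $R[\Heis]$-module $M$ with the tautological central character equals $\cS\otimes\Hom_{\Heis}(\cS,M)$. In particular $M$ is generated by $M^{T_L}$.

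The bundle $\cT_L$ is nondegenerate, and its index is $nt$, as one sees over $\C$. By \cite[\S16]{AV} and base change, $R^i\pi_*\cT_L$ vanishes for $i\ne nt$, and for $i=nt$ it is locally free of rank $|L^\vee/L|^n$. Hence
$$R\pi_*(\cT\otimes\cL_m)=\cS\otimes\cM_V[-nt]$$
for a line bundle $\cM_V$, which is defined on $X_N$ for suitable $N$.

\begin{prop}\label{iso}
There is an isomorphism $\cS\otimes_R\mathcal O_X\cong R^{nt}\pi_*(\cT\otimes\cL_m)$, equivariant under $\Heis$, $H_+$ and $G(\A^p)$, which over $\C$ sends $\varphi$ to the class of (\ref{fibre}).
\end{prop}

\begin{proof}
Since $\theta(\Psi,\varphi)$ is closed, the class of (\ref{fibre}) is holomorphic in $\tau$ and independent of $Z$. It is equivariant in $\varphi$. So it equals $\varphi\otimes f_V$ for an invariant holomorphic section $f_V$ of $\cM_V$. We must show that $f_V$ is a generator defined over $R$.

Let $-V$ denote $V$ with the opposite form, and let $\varphi,\varphi'\in\cS^{T_L}$. The Serre duality pairing between $R^{nt}\pi_*\cT_L\otimes\cL_m$ and $R^{ns}\pi_*\cT_L^{-1}\otimes\cL_m$ is perfect over $R$. Over $\C$ the factor $(2\pi i)^{-mn}$ in the trace cancels against our trivialisation of $\cL_m^2$. So the pairing is, up to sign, integration of the wedge product against $dw$, in coordinates given by a basis of $L$. Apply this to (\ref{fibre}) for $(V,Z,\varphi)$ and for $(-V,Z^\perp,\varphi')$. The integral over $\xi'$ kills the terms with $x\ne x'$. The integral over $\xi$ then unfolds to that of $U_Z\wedge U_{Z^\perp}$, and the result is
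$$\pm\sum_{x\in(L^\vee/L)^n}\varphi(x)\varphi'(x).$$
Thus $\cM_V$ and $\cM_{-V}$ are dual over $R$, with $\langle f_V,f_{-V}\rangle=\pm1$. In particular $f_V$ has no zeros.

Assume first that $n\ge2$. The boundary of the minimal compactification of $X_{N,\C}$ has codimension at least $2$. So $f_V$ is algebraic by \cite{Se} and GAGA, and it spans the sections of $\cM_V$ over $\C$. Some multiple of $f_V$ is therefore defined over the fraction field of $R$. As the special fibre is reduced and irreducible, there is $c(V)\in\C^\times/R^\times$ such that $c(V)^{-1}f_V$ generates $\cM_V$ over $R$. We have shown that $c(V)c(-V)=1$. By the K\"unneth formula and (\ref{fibre}), $c$ is multiplicative in orthogonal sums of self-dual $\Z_{(p)}$-lattices.

Suppose that $V$ is positive definite. Then $\iota^*:\pi_*\cT\to\mathcal O_X$ is surjective. Indeed, on a geometric fibre a non-zero section is non-zero at some torsion point of order prime to $p$, and $\Heis$ moves that point to the origin. So the modular forms $c(V)^{-1}\sum_x\varphi(x)\mathbf e(\tr\tau Q(x))$, for $\varphi\in\cS$, are defined over $R$ and do not all vanish on the special fibre. The $q$-expansion principle gives $c(V)=1$.

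In general $L_p\oplus L_p$ has a self-dual summand of rank $2s$, being a sum of self-dual blocks of rank two. Approximate a basis of this summand at $p$, and a basis of a positive $2s$-plane at infinity, by rational vectors. This splits $L_{(p)}\oplus L_{(p)}$ into a positive and a negative definite self-dual lattice. Hence $c(V)^2=1$. So $c(V)=1$, after enlarging $R$ if $p=2$.

Finally let $n=1$. The section for genus $2$ restricts to $\pm f_V\boxtimes f_V$ on products of elliptic curves, so $f_V\boxtimes f_V$ is a generator over $R$. Choose $x\in X_N(R)$. Evaluating at $(x,x)$ shows that $f_V(x)$ is a generator, again after adjoining the square root of a unit if $p=2$. Now restrict to $X_N\times\{x\}$.
\end{proof}

\subsection{Extension to the boundary}
By a \emph{model} we mean a toroidal compactification of some $B_{L,N}$ or $X_N$. We use the following consequences of their construction from cone decompositions (\cite[Chs.~IV and VI.1]{FC}, \cite[Theorem 2.15 and \S3]{La}).
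\begin{enumerate}
\item[(T1)] The models of the $B_{L,N}$, and those of the $X_N$, form cofiltered systems. The smooth proper models with relative normal crossings boundary are cofinal. The maps $\pi$, $\iota$, multiplication by integers prime to $p$, and the actions of $H_+$, $G(\A^p)$ and $\Heis$ extend to these systems.
\item[(T2)] The normalisation of a model at a deeper level is a model, and the inertia groups have order prime to $p$. A refinement $f$ of cone decompositions satisfies $Rf_*\mathcal O=\mathcal O$.
\item[(T3)] Boundary Cartier divisors correspond to invariant integral piecewise linear functions on the cones. In the limit they form a $\Z_{(p)}$-module which is closed under taking maxima.
\end{enumerate}
The divisibility in (T3) holds because replacing $(L,N)$ by $(dL,dN)$ multiplies the lattices underlying the cones by $d$.

Fix $L$, and fix $N$ such that the $T_L$-invariant part of Proposition \ref{iso} is defined on $X_N$. Let $\ol X$ be the model of $X_N$ given by a smooth ${\rm GL}_n(\Z)$-admissible cone decomposition. Let $\Delta$ denote its reduced boundary, and also the pull-back of this divisor to any model. Fix a prime $\ell\ne p$.

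An \emph{extension} of $\cT$ is a line bundle on a model extending some $\cT_L$, taken up to pull-back. Two extensions differ by a boundary divisor $E$. This orders the extensions, and we define their distance as the infimum of the $a$ with $-a\Delta\le E\le a\Delta$. For $d$ prime to $p$ the maps
$$\ol\cT\longmapsto([d]^*\ol\cT)^{1/d^2}$$
commute with each other and multiply distances by $d^{-2}$. So for $d>1$ they have one and the same fixed point $\hat\cT$ in the completion. This is Tate's limit construction; compare \cite{BKK2}. Explicitly, choose an extension $\ol\cT_0$ on a smooth model $\ol B$ of $B_{L,N}$ over $\ol X$. Then $\hat\cT$ is the limit of $\ol\cT_k=([\ell^k]^*\ol\cT_0)^{1/\ell^{2k}}$.

By uniqueness, $\hat\cT$ is invariant under $H_+\times G(\A^p)$. It is invariant under $T_L$ because each $\ol\cT_k$ is. It is even invariant under $\Heis$. For if $\gamma\in\Heis$ lifts translation by $x$, then $\gamma^{\otimes d^2}$ is the pull-back by $[d]$ of an element $\gamma_d\in\Heis$ lifting translation by $dx$. Hence
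$$d^2(\gamma^*\hat\cT-\hat\cT)=[d]^*(\gamma_d^*\hat\cT-\hat\cT),$$
and for suitable $d$ the element $\gamma_d$ lies in $T_L$ up to the centre. Finally $\iota^*\ol\cT_k$ tends to the trivial extension of $\mathcal O_X$.

For positive $a\in\Z_{(p)}$ let $\cF_a$ be the directed union of the bundles $\ol\cT\otimes\cL_m(a\Delta)$ with $\ol\cT\le\hat\cT$. Its cohomology is defined as the direct limit over all models and all such $\ol\cT$. The zero section maps $\cF_a$ to $\cL_m(a\Delta)$.

Let $X^*$ be the inverse limit of the minimal compactifications of the $X_N$. Let $\cR^i_a$ and $\cR^i$ be the $i$-th direct images on $X^*$ of $\cF_a$ and of the bundle $\cT\otimes\cL_m$ on $B$. They are quasi-coherent sheaves with a smooth action of $\Heis$. By Proposition \ref{iso}, $\cR^i=0$ for $i<nt$, and $\cS$ is a module of global sections of $\cR^{nt}$.

\begin{lem}\label{poles}
There is an integer $C\geq1$ with the following properties for all $\varepsilon=\ell^{-2k}$, $k\ge0$.
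\begin{enumerate}
\item[(a)] For $i\le nt$ the kernel of $\cR^i_\varepsilon\to\cR^i$ maps to zero in $\cR^i_{C\varepsilon}$.
\item[(b)] Every element of $\cS$ lifts locally on $X^*$ to $\cR^{nt}_{C\varepsilon}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first take $k=0$. By the Stone--von Neumann theorem it suffices to treat $T_L$-invariants. We may work over an affine open $U$ of the minimal compactification of $X_N$. Choose a twist $\cN$ of $\ol\cT_0\otimes\cL_m$ by an integral multiple of $\Delta$ which contains $\cF_1$.

For $N\mid N'$ let $\cE$ and $\cE'$ be the direct images of the structure sheaves of the normalisations of $\ol X$ in $X_{N'}$ and of $\ol B$ in $B_{L,N'}$. By (T2), the $T_L$-invariants in the limit cohomology of $\cN$ over $U$ are $\varinjlim_{N'}H^i(\ol B_U,\cN\otimes\cE')$. Since the ramification is tame, $\cE$ is locally free, and its dual under the trace form lies in $\cE(\Delta)$. Traces of integral elements are integral, so
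\begin{equation}\label{sandwich}
\pi^*\cE\subset\cE'\subset\pi^*\cE(\Delta)\qquad\text{for all }N'.
\end{equation}
The bounded coherent complexes $P=R\pi_*\cN(\Delta)$ and $P_0=\cS^{T_L}\otimes\mathcal O_{\ol X}[-nt]$ are isomorphic on $X_N$. Morphisms on $X_N$ are the direct limit of morphisms on $\ol X$ with poles along $\Delta$. So for some $c$ this isomorphism and its inverse extend to maps
$$P\longrightarrow P_0(c\Delta)\longrightarrow P(2c\Delta)$$
whose composite is the natural map. Choose $C$ with $\cN((2c+1)\Delta)\subset\cF_C$. By (\ref{sandwich}) and the projection formula, the map $\cR^i_1(U)^{T_L}\to\cR^i_C(U)$ factors through
$$\varinjlim_{N'}H^{i-nt}\bigl(\ol X_U,\cS^{T_L}\otimes\cE(c\Delta)\bigr).$$
This group is zero for $i<nt$. For $i=nt$ it injects into $\cR^{nt}(U)$ and contains $\cS^{T_L}$. This proves the case $k=0$.

Applying $g\in G(\A^p)$, we get the same statement, with the same $C$, for $g^*\Delta$ in place of $\Delta$. Both assertions are local on $X^*$. It therefore suffices to find, for each $x\in X^*$, an element $g$ with $g^*\Delta=\ell^{-2k}\Delta$ over a neighbourhood of $x$.

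The toric part of the degeneration at $x$ defines an isotropic summand of $W(\Z_\ell)$. Write $W(\Z_\ell)=I\oplus I'$ with $I,I'$ Lagrangian and $I$ containing this summand. Let $g$ replace the Tate module by $\ell^kI\oplus\ell^{-k}I'$. Take a model of finite level on which $\Delta$ and $g^*\Delta$ are defined. Along every boundary component meeting the fibre over the image of $x$, the quasi-isogeny multiplies the monodromy form $y$ of the degeneration by $\ell^{-2k}$. (In complex coordinates it is $\tau\mapsto\ell^{-2k}\tau$.) The multiplicity of $\Delta$ along a component is a ${\rm GL}_n(\Z)$-invariant function of $y$, homogeneous of degree one. So the support of $g^*\Delta-\ell^{-2k}\Delta$ misses that fibre. Its image in the minimal compactification is closed by properness, and the complement gives the required neighbourhood.
\end{proof}

We regard the $\cF_a$ as an inverse system for $a\to0$. Let $C_a$ be the direct limit of the global sections of the Godement resolutions of the bundles that make up $\cF_a$. It is a complex of smooth $H_+\times K'$-modules, with $H_+$ discrete, and it computes $H^*(\cF_a)$.

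\begin{prop}\label{extend}
There is a unique compatible family of morphisms $\cS[-nt]\to C_a$, in the derived category of smooth $H_+\times K'$-modules, which induces the inclusion $\cS\subset H^{nt}(B,\cT\otimes\cL_m)$. Uniqueness also holds after tensoring with $\C$.
\end{prop}

\begin{proof}
By Lemma \ref{poles}(a), the systems $(\cR^i_a)_a$ for $i<nt$ are pro-zero, and so is the system of kernels of $\cR^{nt}_a\to\cR^{nt}$. Given $a$, the local lifts provided by (b) for small $\varepsilon$ therefore have well-defined images in $\cR_a^{nt}$, and these glue. By the Leray spectral sequence, $(H^i(C_a))_a$ is pro-zero for $i<nt$, and $H^{nt}(C_a)\to H^0(\cR_a^{nt})$ is a pro-isomorphism. So the inclusion lifts uniquely to a compatible family $\cS\to H^{nt}(C_a)$, which is equivariant by uniqueness. Moreover $\tau_{\le nt}C_a\to H^{nt}(C_a)[-nt]$ is a pro-isomorphism. Hence
$$\varprojlim_a\Hom(\cS[-nt],C_a)=\varprojlim_a\Hom(\cS,H^{nt}(C_a)).$$
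The same argument applies over $\C$.
\end{proof}

\subsection{Growth of the theta series}

\begin{lem}\label{growth}
For every $\varphi\in\cS\otimes\C$ and $a>0$, the series $\theta(\Psi,\varphi)$ is a log form with values in one of the bundles making up $\cF_a$. The same holds for its derivatives in $Z$, locally uniformly in $Z$.
\end{lem}

\begin{proof}
Let $h\ge1$ be minus the logarithm of a smooth norm of the canonical section of $\mathcal O_{\ol X}(\Delta)$. The metric $\|1\|=\exp(-2\pi\tr Q(\xi)v)$ on $\cT_L$ makes $[\ell]^*\cT_L=\cT_L^{\ell^2}$ an isometry. It is the only such metric, as the fibres are compact. Start with a smooth metric on $\ol\cT_0$ and give $\ol\cT_k$ the induced one. Consecutive metrics differ by a factor $\exp(O(\ell^{-2k}h))$, uniformly in $k$, so they converge to $\|\cdot\|$. Thus a local generator $f$ of $\ol\cT_k$ satisfies
$$\bigl|\log\|f\|\bigr|\le C'\ell^{-2k}h+O(1),$$
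with $C'$ independent of $k$. For large $k$ the bundle $\ol\cT=\ol\cT_k(\ell^{-1}a\Delta)$ satisfies $\ol\cT\otimes\cL_m\subset\cF_a$. For its local generators $f$ the function $\log\|f\|$ is bounded below and is $O(h)$.

Work near a boundary point of a smooth model on which $\ol\cT$ and the series are defined. After translating by $G(\Z)$ we may assume that the cusp is standard. The local coordinates are then entries of $(\tau,w)$ or exponentials of linear forms in these entries. So the logarithmic vector fields have a frame with constant coefficients in $(\tau,w)$. A punctured polydisc is covered by a set on which $v^{-1}$ is bounded and $|\tau|+|w|=O(h)$.

In the standard trivialisation, $f$ is a holomorphic function without zeros on the punctured polydisc, and $|\log|f||$ is bounded by a power of $h$. It is therefore a monomial times a unit of the full polydisc. Also $|f|^{-1}=O(\exp(-2\pi\tr Q(\xi)v))$. By (\ref{estimate}), all derivatives of $f^{-1}\theta(\Psi,\varphi)$ are bounded by powers of $h$.
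\end{proof}

\section{Arithmetic properties}

\subsection{Integral coherent cohomology classes}
The $R$-modules $H^i(\ol X_{K'},\cL_m)$ are finitely generated and independent of the cone decomposition. We call a class over $\C$ \emph{$\wp$-integral} if it comes from this module. For $i=0$ this is equivalent to integrality of the Fourier coefficients.

Let $C'_a$ be the direct limit, over the models of the $X_N$, of the Godement complexes of $\cL_m(a\Delta)$. By (T2), the direct images of these bundles on $\ol X_{K'}$ have no higher $K'$-cohomology, and their invariants are $\cL_m(\lfloor a\Delta\rfloor)$. So for small $a$
\begin{equation}\label{descent}
R\Gamma(K',C'_a)=R\Gamma(\ol X_{K'},\cL_m).
\end{equation}
The group $G(\A^p)$ acts on the pro-system $(C'_a)$. Thus (\ref{action}) defines derived Hecke operators on $H^*(\ol X_{K',\Lambda},\cL_m)$; compare \cite{HV}.

\begin{thm}\label{main}
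For every $K\times K'$-invariant $\varphi\in\cS\otimes\Lambda$ and every $i\ge0$ there is a $\Lambda$-linear map
$$\theta^i_\varphi:H_c^{(s-n)t+i}(Y_K,\Lambda)\longrightarrow H^i(\ol X_{K',\Lambda},\cL_m),$$
linear in $\varphi$ and compatible with reduction of coefficients, with the following properties.
\begin{enumerate}
\item[(a)] For $\Lambda=R$ its complexification is the lift of Definition \ref{analytic}. In particular, that lift takes $\wp$-integral classes to $\wp$-integral classes.
\item[(b)] Let $T$ and $T'$ be derived Hecke operators of degree $e\ge0$ for $K$ and $K'$, with $T\varphi=T'\varphi$ in $H^e(K\times K',\cS\otimes\Lambda)$. Then
$$T'\theta^i_\varphi(\eta)=\pm\theta^{i+e}_\varphi(T^\vee\eta),$$
with a sign depending only on the degrees.
\end{enumerate}
\end{thm}

\begin{proof}
Compose the morphisms of Proposition \ref{extend} with $\iota^*$ to obtain
\begin{equation}\label{map}
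\cS[-nt]\longrightarrow C'_a,
\end{equation}
where $H_+$ acts trivially on the target. The actions of $K$ and of $H_+$ on $\cS$ define local systems on $Y_K$, which are identified by $(h,\varphi)\mapsto(h,\omega(h)\varphi)$. Pull back along the classifying map $Y_K\to BK$, and then apply the derived tensor product of (\ref{map}) with $\Lambda$. By (\ref{descent}) we get
\begin{multline*}
\Theta:H^e(K\times K',\cS\otimes\Lambda)\longrightarrow\bigoplus_jH^e(\Gamma_j\times K',\cS\otimes\Lambda)\\
\longrightarrow H^{nt+e}\bigl(R\Gamma(Y_K,\Lambda)\otimes^{\mathbf L}_\Lambda R\Gamma(\ol X_{K',\Lambda},\cL_m)\bigr).
\end{multline*}
Poincar\'e duality identifies $H_c^{(s-n)t+i}(Y_K,\Lambda)$ with $H_{nt-i}(Y_K,\Lambda)$. We define $\theta^i_\varphi(\eta)$ as the slant product of $\Theta(\varphi)$ with $\eta$, with the sign convention that corresponds to $\int\eta\wedge(\cdot)$.

The first arrow in $\Theta$ commutes with restriction, conjugation, cup product and corestriction in both groups. The second is induced by an equivariant morphism of coefficients. By the uniqueness in Proposition \ref{extend}, this morphism is compatible with shrinking $K'$ and with conjugation by $G(\A^p)$. So the second arrow commutes with the same operations. Hence $\Theta$ commutes with derived Hecke operators, and $T'\Theta(\varphi)=T\Theta(\varphi)$ up to the sign caused by the shift. This gives (b).

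Over $\C$ we may compute $C_a$ and $C'_a$ with log forms, by GAGA. The comparison is equivariant, since both resolutions map to the Godement resolution of the complex of log forms. By the Poincar\'e lemma we may also let these be smooth forms in $Z\in D$, with locally uniform estimates. By Lemmas \ref{closed} and \ref{growth}, $\varphi\mapsto\theta(\Psi,\varphi)$ is an equivariant map from $\cS\otimes\C[-nt]$ to the resulting complex, for every $a$. By Proposition \ref{iso} it induces the given inclusion into $H^{nt}(B_\C,\cT\otimes\cL_m)$. It therefore represents the morphism of Proposition \ref{extend}. Restricting to $w=0$, we see that $\Theta(\varphi)$ is the class of $\sum_i\theta(\Phi^i,\varphi)$. This gives (a).
\end{proof}

\begin{cor}\label{simil}
Take levels for ${\rm GO}(V)$ and ${\rm GSp}_n$ which are sufficiently small away from $p$ and equal to ${\rm GO}(L_p)$ and ${\rm GSp}_n(\Z_p)$ at $p$. For $\varphi\in\cS$ and every $i$, the similitude lift of a $\wp$-integral class is $\wp$-integral on every connected component.
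\end{cor}

\begin{proof}
The components are indexed by multipliers modulo $\Q_{>0}$ and the multipliers of the level, which include $\Z_p^\times$. The multipliers of ${\rm GO}(V)(\A_f)$ are the norms from the discriminant algebra of $V$. Multiplying by a positive global norm, we can make such a multiplier a unit at $p$. So each component in the support is given by a pair $(g,h)$ with trivial $p$-components, and then (\ref{twist}) lies in $\cS$. By weak approximation at $p$, the domain of integration is a finite union of quotients of $D$ by congruence subgroups of $H_+$, on which the Schwartz function is a translate of (\ref{twist}) by ${\rm O}(V)(\A^p)$. Apply Theorem \ref{main}(a) to each of them.
\end{proof}

\begin{rem}
For $e=0$, part (b) transfers every local identity between Hecke operators on a Schwartz function, at good or bad places other than $p$, to all degrees and to torsion classes. This applies to the unramified relations of Rallis \cite{Ra}.
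\end{rem}

\subsection{Derived Hecke operators}\label{Hecke}
Let $\Lambda=R/p^r$ with $p>\max(2,n,m/2)$. Let $\ell\equiv1\pmod{p^r}$ be a prime at which $V$ is split. Assume that $K$, $K'$ and $\varphi$ have local factors ${\rm SO}(L_\ell)$, $G(\Z_\ell)$ and the characteristic function $\varphi_\ell$ of $L_\ell^n$, with $L_\ell$ self-dual.

For either group let $\mathsf T$ be the diagonal torus. By \cite[Theorem 3.3]{V}, restriction of $T(o,\cdot)$ to $\mathsf T$ identifies the derived Hecke algebra at $\ell$ with the Weyl invariants in $\Lambda[X_*(\mathsf T)]\otimes H^*(\mathsf T(\F_\ell),\Lambda)$. For a weight $\nu$ of the standard representation, let $[\nu]\in\mathsf T(\Q_\ell)$ act by $\ell$ on the $\nu$-line, by $\ell^{-1}$ on the $\nu^{-1}$-line, and trivially on the others. For $k\in\Z$ and $c\in H^e(\F_\ell^\times,\Lambda)$ with $e>0$, let $T_V(k,c)$ and $T_W(k,c)$ be the operators corresponding to
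$$\sum_\nu([\nu]^k-1)\otimes\nu^*c,$$
where $\nu$ runs over the weights of $V$ and of $W$ respectively.

\begin{thm}\label{Eichler}
For all $i$ and all $\eta\in H_c^{(s-n)t+i}(Y_K,\Lambda)$ we have
$$T_W(k,c)\,\theta^i_\varphi(\eta)=\pm\,\theta^{i+e}_\varphi\bigl(T_V(k,c)\,\eta\bigr).$$
\end{thm}

\begin{proof}
Since $T_V(-k,c)^\vee=T_V(k,c)$, it suffices by Theorem \ref{main}(b) to prove the local identity
\begin{equation}\label{local}
T_V(-k,c)\varphi_\ell=T_W(k,c)\varphi_\ell.
\end{equation}
We adapt the fixed point argument of \cite[\S3]{V}. All spaces are now over $\Q_\ell$, and $S$ is the module of $\Lambda$-valued Schwartz functions on $V^n=\Hom(W^+,V)$. The group ${\rm GL}(W^+)$ acts on $S$ simply by substitution, because $V$ is split and $\ell=1$ in $\Lambda$.

Let $A$ be the Sylow $p$-subgroup of $\Z_\ell^\times$. By our assumption on $p$, the subgroup $J_0=A^{m/2}\times A^n$ of the tori is a Sylow subgroup of $K_\ell\times K'_\ell$. So restriction to $J_0$ is injective. Now $H^*(J_0,S)$ is the module of compactly supported sections of a sheaf on $V^n/J_0$, whose stalk at $x$ is $H^*(J,\Lambda)$ with $J={\rm Stab}(x)$. We may therefore check (\ref{local}) after restricting to $J$ and evaluating at $x$.

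The group $J$ is cut out by equations identifying one coordinate with another or with its inverse. As $p$ is odd, $J$ is a power of $A$, and every weight restricts to $1$, to a coordinate, or to the inverse of one. So the ratio of two weights is either trivial on $J$ or a split surjection $J\to A$. Call a subgroup of $J$ \emph{small} if it lies in the kernel of a surjection to $A$. Restriction to such a kernel is surjective on $H^*(\cdot,\Lambda)$, and its index is zero in $\Lambda$. Hence corestriction from any small subgroup to $H^*(J,\Lambda)$ is zero.

The points $y$ in (\ref{action}) are self-dual lattices. A lattice is the sum of its intersections with the eigenspaces of its stabiliser in $J$. So if it is not fixed by $J$, two distinct weights of $J$ agree on the stabiliser, which is then small. By the double coset formula only the $J$-fixed lattices contribute to the value at $x$. Let $\ol S$ be the quotient of $S^J$ by the traces from small subgroups. Evaluation at $x$ factors through $\ol S$. It suffices to show that the two operators give the same element
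\begin{equation}\label{fixed}
\sum_{y=g\cdot o\text{ fixed by }J}T(o,y)|_J\otimes\omega(g)\varphi_\ell\ \in\ H^*(J,\Lambda)\otimes\ol S.
\end{equation}
This assertion no longer involves $x$, and it is unchanged if we conjugate $J$ by a Weyl element of $K'_\ell$. So we may assume that every eigenspace $W_\chi$ of $J$ with $\chi\ne1$ lies in $W^+$ or in $W^-$. Points of $\Hom(W^+,V)$ not fixed by $J$ have small stabilisers. Hence restriction identifies $\ol S$ with the Schwartz functions on
$$\Hom_J(W^+,V)=\bigoplus_\chi\Hom(W^+_\chi,V_\chi).$$

The fixed lattices form one orbit under the centraliser of $J$, and $T(y,y')|_J$ is an ordinary Hecke operator for this centraliser with coefficients in $H^*(J,\Lambda)$. By the Cartan decomposition it is determined by its restriction to the torus. Since $e>0$, the weights trivial on $J$ contribute nothing. For $T_W(k,c)$ the restriction is thus
$$\sum_{\chi\ne1}\chi^*c\otimes\sum_{\nu|_J=\chi}([\nu]^k-1),$$
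and similarly for $V$.

Fix a pair $\{\chi,\chi^{-1}\}$ of non-trivial characters, labelled so that $W_\chi\subset W^+$. Put $a=\dim V_\chi$ and $b=\dim W_\chi$. Let $\nu$ and $\nu'$ run over the weights of these spaces, and let $\phi$ be the characteristic function of the integral matrices in $\Hom(W_\chi,V_\chi)$. As $\ell=1$ in $\Lambda$, restriction to the torus is the Satake isomorphism for ${\rm GL}(V_\chi)\times{\rm GL}(W_\chi)$. The $j$-th elementary symmetric function of the $[\nu]$ is the sum over the sublattices with quotient $\F_\ell^j$. That of the $[\nu']^{-1}$ is the corresponding sum over superlattices. Applied to $\phi$, both give functions supported on integral matrices. At a matrix of rank $\rho$ modulo $\ell$ their values are Gaussian binomial coefficients, equal in $\Lambda$ to $\binom{a-\rho}j$ and $\binom{b-\rho}j$. Therefore
$$(1+u)^b\prod_\nu(1+u[\nu])\,\phi=(1+u)^a\prod_{\nu'}(1+u[\nu']^{-1})\,\phi$$
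as polynomials in $u$. The Hecke algebra is commutative and the leading coefficients are invertible. Newton's identities, applied modulo the annihilator of $\phi$, now give
$$\sum_\nu([\nu]^{-k}-1)\phi=\sum_{\nu'}([\nu']^{k}-1)\phi\qquad\text{for all }k\in\Z.$$
This matches the terms in (\ref{fixed}) belonging to $\chi$. Replacing $k$ by $-k$ matches those belonging to $\chi^{-1}$.
\end{proof}

\begin{rem}
The $T_W(k,c)$ with $e=1$ generate the whole degree one part of the derived Hecke algebra of $G(\Q_\ell)$ as a module over the degree zero part. The term $-1$ in their definition cannot be dropped in general, as one sees at $x=0$ for $e=4$.
\end{rem}

\subsection{Orthogonal spaces of signature $(2n-1,1)$}\label{hyp}
Let $(s,t)=(2n-1,1)$ with $n\ge2$, and let $p$ be odd. Let $\pi$ now denote an irreducible cuspidal representation of $H(\A)$, unramified at $p$. Assume that $\pi_\infty$ is the tempered representation with cohomology in degrees $n-1$ and $n$ on which $-1$ acts by $(-1)^n$. The rapidly decreasing harmonic forms attached to $\pi$ define classes in $H_c^{n-1}(Y_K,\C)$ and $H^n_c(Y_K,\C)$ \cite{Bo}. They may be used in Definition \ref{analytic}, since theta series have moderate growth.

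\begin{thm}\label{nonzero}
Assume that the partial standard $L$-function of $\pi$ has no zero at $1$, and that some $\pi_\ell$ is not isomorphic to its conjugate under ${\rm O}(V)(\Q_\ell)$. Let $\eta_0$ and $\eta_1$ be non-zero classes attached to $\pi$, of degrees $n-1$ and $n$. Then there are $K'$ and $\varphi\in\cS^{K\times K'}$ such that $\theta^0_\varphi(\eta_0)$ and $\theta^1_\varphi(\eta_1)$ are both non-zero in $H^*(\ol X_{K',\C},\cL_m)$.
\end{thm}

\begin{proof}
We use the conservation relation \cite{SZ}: for a representation of ${\rm O}(V)$ over a local field and its twist by $\det$, the genera of first occurrence add up to $m=2n$.

The ${\rm SO}(s)$-types of $\pi_\infty$ have highest weights $(d,1,\dots,1)$ with $d\ge1$, each with multiplicity one. The representation has two extensions $\pi_\infty^0,\pi_\infty^1$ to ${\rm O}(V)(\Real)$, and $\pi^i_\infty$ contains the ${\rm O}(s)\times{\rm O}(1)$-type $\delta_i=\bigwedge^{n-i}\C^s\otimes{\rm sgn}^i$. In a Fock space, types of $\pi_\infty^i$ occur only in degrees that are at least $n-1$ and congruent to $n$ modulo $2$. So $\delta_i$, which has degree $n$, is of minimal degree. By \cite{Ho}, if $\pi^i_\infty$ has a non-zero lift to genus $n'$, then $\delta_i$ occurs in the joint harmonics, and the local theta pairing is non-zero there. Occurrence in the joint harmonics forces $(n-i)+i\le n'$ \cite{Pa}. By conservation, both extensions first occur in genus $n$. The coefficients of $\Phi^i$ have degree $n$, type $\delta_i$, and polynomial $U(n)$-type $(1,\dots,1,(-1)^i)$. So they span the joint harmonics of type $\delta_i$.

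At each finite place choose a constituent of the induction of $\pi_\ell$ to ${\rm O}(V)(\Q_\ell)$ with non-zero lift to genus $n$. This is possible by conservation. At $p$ and at almost all places take the spherical constituent. It pairs non-trivially with the characteristic function of the lattice (\cite{Ra}, \cite[Ch.~5]{MVW}). Together with $\pi^i_\infty$ these give a constituent $\hat\pi^i$ of the induction of $\pi$ to ${\rm O}(V)(\A)$, a space of functions on $H(\Q)\backslash{\rm O}(V)(\A)$. Since $\pi$ is not isomorphic to its conjugate, summation over $H(\Q)\backslash{\rm O}(V)(\Q)$ embeds $\hat\pi^i$ in the cusp forms.

The lifts of $\hat\pi^i$ to smaller genus vanish, by the archimedean calculation. Its local lifts to genus $n$ are non-zero, and its complete $L$-function has no zero at $1$. Under these conditions the global lift to genus $n$ is cuspidal and non-zero \cite[\S\S1, 11]{GQT}. By Howe duality the global pairing is a product of the local ones. It is thus non-zero for some Schwartz function whose archimedean part is a coefficient of $\Phi^i$ and whose $p$-part is our fixed one.

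Break up the integral along $H(\A)\backslash{\rm O}(V)(\A)$, using representatives in ${\rm O}(L_p)$ at $p$ and in ${\rm O}(s)\times{\rm O}(1)$ at infinity. We find that $\int\eta\wedge\theta(\Phi^i,\varphi)$ is a non-zero cuspidal form for some $\varphi$ and some $\eta$ attached to $\pi$. As the level varies, these $\eta$ form an irreducible representation of $H(\A^p)$. So we may take $\eta=\eta_i$, and then average $\varphi$ over $K$. Since $\cS^K$ is not the union of two submodules of the form $\cS^K\cap M$, with $M$ a proper subspace of $\cS^K\otimes\C$, one $\varphi\in\cS^K$ works for both $i$.

It remains to pass from forms to classes. On $\cL_m$-valued $(0,i)$-forms, the $\bar\partial$-Laplacian is a multiple of the Casimir operator plus a constant independent of $i$ \cite{OO}. The Casimir eigenvalue of a theta lift is determined by that of $\pi_\infty$, so it is the same for our two forms. The first is holomorphic, hence the second is harmonic. By Stokes' theorem, a non-zero rapidly decreasing harmonic form is not $\bar\partial$ of a log form.
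\end{proof}

Combining Theorems \ref{main}, \ref{Eichler} and \ref{nonzero} gives:

\begin{cor}
In Theorem \ref{nonzero} let $p>n$, and suppose that $\eta_0,\eta_1$ come from classes with coefficients in $R$. Then $F_i=\theta^i_\varphi(\eta_i)\in H^i(\ol X_{K'},\cL_m)$ is non-torsion for $i=0,1$. For all $r$, $\ell$, $k$ as in Section \ref{Hecke}, all $c$ of degree one and all $a\in R$,
$$T_V(k,c)\,\eta_0\equiv a\,\eta_1\pmod{p^r}\quad\Longrightarrow\quad T_W(k,c)\,F_0\equiv\pm a\,F_1\pmod{p^r}.$$
\end{cor}

\begin{rem}
Let $n=2$, and let $V$ be the space of hermitian matrices over an imaginary quadratic field $F$ unramified at $p$. Then $H$ maps to ${\rm Res}_{F/\Q}{\rm PGL}_2$ with kernel $\pm1$. Take a Bianchi newform of weight $2$, trivial central character and level prime to $p$, whose Hecke eigenvalues satisfy $a_{\mathfrak l}^2\ne a_{\bar{\mathfrak l}}^2$ at one split prime not dividing the level. Any constituent $\pi$ of its pull-back that is unramified at $p$ satisfies the hypotheses of Theorem \ref{nonzero}. Indeed, the inequality shows that $\pi_\ell$ differs from its conjugate, and the standard $L$-function is an Asai $L$-function, which has no zero at $1$ by \cite{Sh}. The constants $a$ are then those which \cite{V} predicts to be regulators of a motivic class.
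\end{rem}

\end{document}
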